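\documentclass[lettersize,onecolumn]{IEEEtran}
\usepackage{amsmath,amsfonts,amssymb,amsthm,cite}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\avg}[1]{\langle #1\rangle}

\begin{document}

\title{Self-consuming quantum registers: Minimax bounds for online shadow tomography}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In online shadow tomography, an estimator holds $n$ copies of an unknown $d$-dimensional quantum state and must report, to within $\epsilon$, the expectations of $m$ adaptively chosen observables. Every answer disturbs the copies from which the next one is computed. For protocols whose cost is polylogarithmic in $m$ and $d$, successive works have reduced the dependence on accuracy from $\epsilon^{-8}$ to $\epsilon^{-4}$ to $\epsilon^{-3}$, while lower bounds scale as $\epsilon^{-2}$.

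We show that the exponent is $2$. Our approach resembles an idea of Kanabar and Gastpar from the study of model collapse: data contaminated by an estimator's own output remain useful if the contamination is subtracted and batches are weighted by their reliability. We treat measurement back-action as such a contamination and learn it from disagreements between batches. The resulting estimator uses $\Oc\big(\epsilon^{-2}(\sqrt{\log d}+\log^3(1/\epsilon))\log(m\log d/\epsilon)\big)$ copies. It follows that the minimax number of copies is $\Theta(\sqrt{\log d}\,\log m/\epsilon^2)$ under mild conditions on the parameters. For unrestricted dimension we improve the known bound $\Oc(\sqrt m/\epsilon^2)$ to $\tilde\Oc(\sqrt m/\epsilon^{3/2}+1/\epsilon^2)$, without a matching lower bound.
\end{abstract}

\section{Introduction}
\IEEEPARstart{P}{redicting} many properties of a quantum state from few copies is a basic task of quantum statistics. Aaronson \cite{aaronson} named it shadow tomography and showed that the number of copies can be polylogarithmic in both the dimension and the number of observables. In the online version \cite{ar,bo}, each observable must be answered before the next is revealed, and may depend on the earlier answers.

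A protocol with so few copies has to reuse them. Its data at any stage have been altered by its own measurements, and the next observable may be aimed at the alteration. The usual remedy is to measure so gently that the accumulated change stays below the target accuracy $\epsilon$. The best bound obtained in this way scales as $\epsilon^{-3}$ \cite{copw}.

A feedback loop of the same shape appears in the study of model collapse. Kanabar and Gastpar \cite{kg} consider batches drawn from $\alpha P+(1-\alpha)\hat P$, where $P$ is the true distribution and $\hat P$ is the previous estimate. They do not require the contamination to be small. They subtract it, which leaves conditionally unbiased errors whose variances add, and they merge batches with inverse-variance weights. In this paper we treat quantum registers in a similar way, and allow the disturbance of a batch to be much larger than $\epsilon$.

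\subsection{Contributions}
Our main result is an estimator for online shadow tomography whose cost scales as $\epsilon^{-2}$, up to logarithms, for arbitrary states and non-commuting observables (Theorem~\ref{thm:upper}). It matches the lower bound of Theorem~\ref{thm:lower} up to an absolute constant when there are many observables and $\log d\ge\log^6(1/\epsilon)$ (Proposition~\ref{prop:matching}). The lower bound is classical, and is due to Lyu and Talwar \cite{lt} up to a factor $\log(1/\epsilon)$. We include a short proof so that the comparison is self-contained.

For observables of low rank, the dimension can be replaced by the rank (Corollary~\ref{cor:rank}). A variant of the estimator improves the best dimension-free bound (Proposition~\ref{prop:free}), although a gap remains in that regime. Table~\ref{tab:regimes} collects these results.

\begin{table}[h]
\centering
\caption{Copies needed for online shadow tomography with failure probability $1/3$}
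\def\arraystretch{1.7}
\begin{tabular}{|c|c|c|c|}
\hline
\textbf{Regime} & \textbf{Earlier bound} \cite{copw} & \textbf{Upper bound here} & \textbf{Lower bound}\\
\hline
\eqref{eq:range} and $\log d\ge\log^6\frac1\epsilon$ & $\Oc(\sqrt{\log d}\log m/\epsilon^3)$ & \multicolumn{2}{c|}{$\Theta(\sqrt{\log d}\log m/\epsilon^2)$}\\
\hline
\eqref{eq:range} and $\log d<\log^6\frac1\epsilon$ & $\Oc(\sqrt{\log d}\log m/\epsilon^3)$ & $\Oc(\log^3(1/\epsilon)\log m/\epsilon^2)$ & $\Omega(\sqrt{\log d}\log m/\epsilon^2)$\\
\hline
Unrestricted $d$ & $\Oc(\sqrt m/\epsilon^2)$ & $\tilde\Oc(\sqrt m/\epsilon^{3/2}+1/\epsilon^2)$ & $\tilde\Omega(\sqrt m/\epsilon+1/\epsilon^2)$ \cite{su}\\
\hline
\end{tabular}
\label{tab:regimes}
\end{table}

\subsection{Related work}
Aaronson and Rothblum \cite{ar} related gentle measurement to differential privacy and gave an online protocol with $\tilde\Oc(\log^2m\log^2d/\epsilon^8)$ copies. B\u{a}descu and O'Donnell \cite{bo} combined threshold search with online learning of states \cite{achkn} to reach $\tilde\Oc(\log^2m\log d/\epsilon^4)$. The closest earlier work is that of Chen, O'Donnell, Pelecanos and Wright \cite{copw}, whose bounds appear in Table~\ref{tab:regimes}.\footnote{The preprints \cite{copw,jhl} are described from memory. No proof below depends on them.} They quantify the damage done by soft threshold measurements through a quantum Efron--Stein decomposition. Our Lemma~\ref{lem:backaction}, and our use of the overlap with a purification to measure damage, are in the same spirit. What we add is the correction of that damage.

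When all observables are given in advance, the rate $\epsilon^{-2}$ is known at very high precision \cite{cll} and, more recently, with a dimension-free polylogarithmic dependence on $m$ \cite{jhl}. Theorem~\ref{thm:lower} rules out a bound of the latter kind in the online problem.

For diagonal states and observables, the problem is adaptive data analysis \cite{dfhprr,hu}. Private multiplicative weights \cite{hr} gives the rate $\epsilon^{-3}$ there \cite{bnsssu}. Lyu and Talwar \cite{lt}, following \cite{su,nsssu}, showed that this rate is essentially optimal for estimators whose answers must also be close to the empirical means, and asked what happens without that requirement. Our estimator does not satisfy the requirement. The classical gap is taken up in the recent preprint of Gribelyuk et al.\ \cite{gribelyuk}, and we claim no novelty for the diagonal case.

Several tools we use have classical precedents. Charging only for positive outcomes is the principle of the sparse vector and target-charging techniques \cite{cl}. Comparing an answer with the posterior mean of the data is due to Jung et al.\ \cite{jung}. Squared Schatten norms are standard regularizers in online matrix learning \cite{kst}.

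\subsection{In what sense does a register consume itself?}
Consider one soft collective test (Definition~\ref{def:test}) of a projector $E$ on fresh copies of $\rho$. Averaged over the outcome, the test leaves each copy in the state
\[
\alpha\rho+(1-\alpha)\big(E\rho E+(I-E)\rho(I-E)\big)
\]
for some $\alpha\in[0,1]$. As in \cite{kg}, a sample is either real or a product of the estimation procedure, and it carries no label. We use no theorem of \cite{kg}, but the three steps of its upper bound all have counterparts here.

\subsubsection{Subtraction} Each batch reports its raw average minus a correction for the feedback. In \cite{kg} the contaminant is known. Here it depends on $\rho$ and must be learned.

\subsubsection{Conditional unbiasedness} A test of strength $\kappa$ moves the conditional state of a copy, but the conditional mean of the move is only $\Oc(\kappa^2)$. Disturbances therefore add in squares.

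\subsubsection{Inverse-variance weights} When two batches disagree, each correction is moved in proportion to the squared disturbance that its batch is allowed to carry.

\subsection{Notation}
We write $[a:b]$ for the integers from $a$ to $b$, $x_+=\max(x,0)$, and $\log$ for the binary logarithm. For matrices, $\|\cdot\|$ is the operator norm, $\|\cdot\|_p$ is the Schatten $p$-norm and $\preceq$ is the semidefinite order. For a unit vector $\Psi$, $\avg{A}_\Psi=\langle\Psi|A|\Psi\rangle$. If $A$ acts on one copy, $[A]_j$ is the average over the copies in batch $j$ of $A$ acting on that copy. The symbols $\Oc,\Omega,\Theta$ hide absolute constants, and a tilde also hides logarithmic factors. Throughout, $m,d\ge4$ and $\epsilon,\beta\in(0,1/2]$.

\section{Problem Setup}
\begin{defn}[Online shadow tomography]
An estimator receives $\rho^{\otimes n}$ for an unknown density matrix $\rho$ on $\mathbb C^d$. At each stage $t\in[1:m]$, an analyst sends the description of a matrix $0\preceq E_t\preceq I$. The estimator measures its register and returns a number $a_t$. The analyst may be randomized, may know $\rho$, and may choose $E_t$ as a function of $a_1,\dots,a_{t-1}$.
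\end{defn}

\begin{defn}[Minimax number of copies]
Let $n^*(m,d,\epsilon,\beta)$ be the least $n$ for which some estimator satisfies
\[
\Pr\Big\{\max_{t\in[1:m]}|a_t-\tr(\rho E_t)|>\epsilon\Big\}\le\beta
\]
for every $\rho$ and every analyst.
\end{defn}

As is usual for this problem, measurements may act jointly on all copies and computation is unrestricted.

\section{Main Results}
\subsection{Bounds on the minimax number of copies}

\begin{theorem}[Minimax lower bound; cf.\ \cite{lt}]\label{thm:lower}
If
\begin{equation}\label{eq:range}
\epsilon\le\frac1{25000},\qquad m\ge\frac{\log^2d}{\epsilon^{16}},\qquad d\ge\frac{\log^4m}{\epsilon^{8}},
\end{equation}
then $n^*(m,d,\epsilon,1/3)=\Omega\big(\sqrt{\log d}\,\log m/\epsilon^2\big)$.
\end{theorem}

\begin{theorem}[Upper bound]\label{thm:upper}
There is an absolute constant $C$ such that, for all $m,d,\epsilon,\beta$,
\begin{equation}\label{eq:upper}
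n^*(m,d,\epsilon,\beta)\le\frac{C}{\epsilon^2}\left(\sqrt{\log d}+\log^3\frac1{\epsilon\beta}\right)\log\left(\frac{m\log d}{\epsilon\beta}\right)\log\frac1\beta .
\end{equation}
\end{theorem}

The dimension enters the proof only through a Schatten norm of the observables, which gives the following extension.

\begin{corollary}[Observables of low rank]\label{cor:rank}
Suppose that $\tr E_t^2\le r$ for every $t$, for a known $r\ge4$. Then, in any dimension, the number of copies in \eqref{eq:upper} suffices with $d$ replaced by $r$.
\end{corollary}

For example, the fidelities of $\rho$ with $m$ adaptively chosen pure states can be estimated from $\Oc(\epsilon^{-2}\log^3(1/\epsilon)\log(m/\epsilon))$ copies. Theorem~\ref{thm:lower} is proved in Appendix~\ref{app:lower}. Theorem~\ref{thm:upper} and Corollary~\ref{cor:rank} are proved in Appendix~\ref{app:upper}.

\subsection{Baseline: estimation without feedback}
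If the observables commute and are fixed in advance, one can measure every copy in a common eigenbasis. By Hoeffding's inequality, $\lceil\ln(2m/\beta)/(2\epsilon^2)\rceil$ copies then suffice. In the matching regime below, adaptivity and back-action together cost a factor $\Theta(\sqrt{\log d})$ over this baseline. Since Theorem~\ref{thm:lower} uses only diagonal matrices, back-action costs at most a constant factor beyond adaptivity.

\section{Discussion}
\subsection{The order-optimal estimator}
The copies are divided into batches $1,\dots,L$, and an empty batch $0$ supplies the answers. Batch $j$ is allowed a squared disturbance of order $\gamma_j=4^{1-j}$. The first batch may thus be disturbed by a constant amount, while the last is nearly intact. Each batch has a corrected reading of the current observable, and neighboring readings are compared by soft threshold tests. If all tests are silent, the reading of batch $0$ is close to that of batch $L$ and is released.

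When a test raises an alarm, we do not know which of the two batches is wrong, so we move both corrections. The unknown value $\tr(\rho E)$ cancels from the change in a joint potential, and the potential decreases. The batch sizes are chosen so that this decrease pays for the back-action of the test.

Measured copies are entangled, and their state keeps changing. There is thus no fixed sample whose bias could be learned, and no independence from which to derive concentration. The proof needs neither, because the potential is the expectation of an observable in the current state of the register.

\subsection{The two correction terms}
The correction of batch $j$ is described by a Hermitian matrix $H$. Its first part replaces $E$ by $E-\frac12(HE+EH)$, which for diagonal matrices reweights the sample. In the quantum setting this cannot suffice. If the copies have drifted to a pure state $\varphi$ and $E\varphi=0$, the reweighted observable has mean zero for every $H$, whereas $\tr(\rho E)$ may be positive.

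What reweighting misses, however, is of second order in the disturbance. We correct it by an additive term of size $\Oc(\gamma_j)$, and only this term involves the dimension. The factor $\sqrt{\log d}$ consequently multiplies a geometric series over the batches, and no further logarithm is attached to it in \eqref{eq:upper}.

\subsection{General regimes}
\begin{proposition}\label{prop:matching}
Assume \eqref{eq:range}. If $\log d\ge\log^6(1/\epsilon)$, then
\[
n^*(m,d,\epsilon,1/3)=\Theta\left(\frac{\sqrt{\log d}\,\log m}{\epsilon^2}\right).
\]
Otherwise the upper and lower bounds differ by a factor $\Oc(\log^{5/2}(1/\epsilon))$.
\end{proposition}
\begin{IEEEproof}
Under \eqref{eq:range} we have $\log(m\log d/\epsilon)=\Oc(\log m)$ and $\log d\ge\log(1/\epsilon)$. The ratio of the bounds in Theorems~\ref{thm:upper} and \ref{thm:lower} is therefore $\Oc(1+\log^3(1/\epsilon)/\sqrt{\log d})$, which gives both claims.
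\end{IEEEproof}

When the dimension is very large compared with the number of observables, it is better to drop the additive term and allow less disturbance.

\begin{proposition}\label{prop:free}
For every $d$,
\[
n^*(m,d,\epsilon,1/3)=\Oc\left(\Big(\frac{\sqrt m}{\epsilon^{3/2}}+\frac1{\epsilon^2}\Big)\log\frac m\epsilon\,\log^3\frac1\epsilon\right).
\]
\end{proposition}
The proof is in Appendix~\ref{app:free}. We do not know whether the exponent $3/2$ is optimal.

\section{Conclusion and Future Work}
We have determined the minimax number of copies for online shadow tomography with many observables, by treating back-action as contamination that can be learned and subtracted.

Three questions remain. The first is whether the dimension-free cost grows as $\sqrt m/\epsilon$, as $\sqrt m/\epsilon^{3/2}$, or at an intermediate rate. The second is how much of the term $\log^3(1/\epsilon)$ is necessary in small dimension. The third concerns efficiency: our estimator stores $d\times d$ matrices and uses collective measurements, so the result is a statement about the number of copies only.

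\appendices
\section{Proof of the minimax lower bound}\label{app:lower}
The argument combines interactive fingerprinting with one-time pads \cite{hu,su}, clipped scores \cite{nsssu}, and composition with a reconstruction step \cite{buv,lt}. Let $\operatorname{clip}$ denote projection onto $[-1,1]$. The following form of the fingerprinting lemma is proved in Appendix~\ref{app:aux}.

\begin{lemma}\label{lem:fp}
Let $\vartheta$ be uniform on $[0,1]$ and, given $\vartheta$, let $y_1,\dots,y_k$ be i.i.d.\ $\mathrm{Bern}(\vartheta)$, where $k\ge0$. Let $\hat y$ be a function of these bits and of independent randomness. Fix $\lambda\in[0,1]$ and put $e=\operatorname{clip}(48(\hat y-\lambda\vartheta))$. Then
\[
\Ex\Big[e\sum_{i=1}^k(y_i-\vartheta)\Big]\ge48\lambda\,\Ex\Big[\vartheta(1-\vartheta)\mathbf 1\big\{|\hat y-\lambda\vartheta|<\tfrac1{48}\big\}\Big]-\frac12 .
\]
\end{lemma}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:lower}]
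Put
\[
T=\lfloor\tfrac12\log d\rfloor,\quad b=\lfloor\tfrac12\log m\rfloor,\quad h=\lfloor(25000\epsilon)^{-2}\rfloor,\quad G=bh,\quad N=10^5T .
\]
Suppose that an estimator with $n<G\sqrt T/10$ copies has failure probability at most $1/3$. A contradiction will prove the theorem.

\emph{The state.} There are $G$ cells, indexed by $[1:b]\times[1:h]$, with $N$ individuals in each. Every individual $w$ receives an independent uniform pad $z(w)\in\{0,1\}^T$. Let $\rho$ be the diagonal state that is uniform on the pairs $(w,z(w))$. Since $T\le2d^{1/4}$, the number of possible pairs is $GN2^T\le\epsilon^{-2}d^{3/4}\log m\le d$. We may give the estimator $n$ classical samples, from which it can prepare its copies. Let $\mathcal I$ be the set of sampled individuals.

\emph{The sign patterns.} Let $\mathcal W$ be a four-wise independent family of at most $(2h)^4$ vectors in $\{\pm1\}^h$, obtained from polynomials of degree at most three over a binary field. Let $\mathcal S$ consist of the vectors $\chi[g,i]=s[g]\omega[i]$ with $s\in\{\pm1\}^b$ and $\omega\in\mathcal W$. For $x\in\mathbb R^G$ with rows $x_g$, the inequality $\Ex|X|\ge(\Ex X^2)^{3/2}(\Ex X^4)^{-1/2}$ gives
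\begin{equation}\label{eq:recon}
\max_{\chi\in\mathcal S}\chi\cdot x\ \ge\ \sum_{g}\Ex_\omega|\omega\cdot x_g|\ \ge\ \sum_g\frac{\|x_g\|_2}{\sqrt3}\ \ge\ \frac{\|x\|_1}{\sqrt{3h}} .
\end{equation}

\emph{The analyst.} Each individual has a score, initially $0$, and is active while the absolute value of that score is at most $4\sqrt T$. In round $t\in[1:T]$ the analyst does the following.
\begin{enumerate}
\item For each cell $c$, draw a fresh uniform $\vartheta_c\in[0,1]$. Draw independent bits $y(w)\sim\mathrm{Bern}(\vartheta_c)$ for its active individuals, and set $y(w)=0$ for the others. Let $\lambda_c$ be the active fraction of the cell and $\bar y_c$ the mean of its $N$ bits.
\item Put $y'(w)=y(w)\oplus z(w)[t]$. For each $\chi\in\mathcal S$, ask the diagonal observable
\[
(w,z)\mapsto\tfrac12+\tfrac12\chi[c(w)]\,\big(y'(w)\oplus z[t]\big),
\]
where $c(w)$ is the cell of $w$. Its expectation is $\frac12+\chi\cdot\bar y/(2G)$.
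\item Choose, by a fixed rule, $\hat y\in[0,1]^G$ minimizing the largest difference between $\frac12+\chi\cdot\hat y/(2G)$ and the corresponding answer.
\item Put $e_c=\operatorname{clip}(48(\hat y_c-\lambda_c\vartheta_c))$, and add $e_c(y(w)-\vartheta_c)$ to the score of each active $w$ in cell $c$.
\end{enumerate}
The number of observables is at most $T2^b(2h)^4\le\epsilon^{-8}\sqrt m\log d\le m$.

\emph{Unsampled individuals.} Condition on the sample and the earlier rounds. The bits $y'(w)$ with $w\notin\mathcal I$ are uniform and independent of the current $(\vartheta,y)$. Hence $\hat y$ is a function of $(y(w))_{w\in\mathcal I}$ and independent randomness. The score of an unsampled individual is therefore a martingale with second moment at most $T/4$, and that individual is inactive in a given round with probability at most $1/64$. Sampled individuals form at most a $1/64$ fraction of the population.

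\emph{Sampled individuals.} Fix a round and let $c$ be an independent uniform cell. Consider four bad events.
\begin{itemize}
\item The estimator fails. This has probability at most $1/3$.
\item $\lambda_c<1/2$. This has probability at most $1/16$, since $\Ex[1-\lambda_c]\le1/32$.
\item The estimator succeeds but $|\hat y_c-\bar y_c|\ge1/96$. On success, \eqref{eq:recon} gives $\|\hat y-\bar y\|_1/G\le4\epsilon\sqrt{3h}$, so this has probability at most $1/32$.
\item $|\bar y_c-\lambda_c\vartheta_c|\ge1/96$. By Chebyshev's inequality this has probability at most $96^2/(4N)\le1/32$.
\end{itemize}
Their union has probability at most $1/2$. The expectation of $\vartheta_c(1-\vartheta_c)$ restricted to its complement is thus at least $\frac16-\frac18=\frac1{24}$.

Apply Lemma~\ref{lem:fp}, conditionally on the sample and the earlier rounds, to the active sampled individuals of each cell. The expected total score of $\mathcal I$ grows in each round by at least $G(48\cdot\frac12\cdot\frac1{24}-\frac12)=G/2$. No score ever exceeds $5\sqrt T$. Hence $GT/2\le5n\sqrt T$, a contradiction.
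\end{IEEEproof}

\section{Proofs of the minimax upper bounds}\label{app:upper}
\subsection{The estimator}
\begin{defn}[Soft test]\label{def:test}
Let $f(x)=1/(1+e^{-x})$. The soft test of a Hermitian operator $Z$ is the measurement with Kraus operators $M_1=\sqrt{f(Z)}$ and $M_0=\sqrt{I-f(Z)}$. Outcome $1$ is called an alarm.
\end{defn}

Put $p=\log d\ge2$, so that every observable satisfies $\|E\|_p\le2$. For Hermitian $H$ let $F(H)=\|H\|_p^2$. This function is convex, with gradient $F'(H)=2\|H\|_p^{2-p}|H|^{p-2}H$ and $F'(0)=0$.

Let $\gamma_j=4^{1-j}$ for $j\ge0$, and let $L$ be the least integer with $\gamma_L\le\beta\epsilon^2/(8p)$. Define
\begin{gather*}
v_j=\gamma_j+8p\gamma_j^2,\qquad
\tau_j=\frac{\epsilon}{56}\Big(2^{-j/4}+\frac1L\Big),\qquad
\theta_j=\frac{\tau_j}{4v_{j-1}},\\
K=\left\lceil\frac{16v_0}{\tau_L^2}\right\rceil,\qquad
U=2L(m+K),\qquad
\ell=\ln\frac{64U}{\gamma_L},\qquad
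n_j=\left\lceil\frac{54\,\ell}{\tau_{j+1}^2}\sqrt{\frac{v_{j-1}}{\gamma_j}}\right\rceil .
\end{gather*}
The sequences $v_j$ and $\tau_j$ are decreasing, and $\bar\tau:=\sum_{j=1}^L\tau_j\le\epsilon/8$.

A \emph{run} uses batches $j\in[1:L]$ of $n_j$ fresh copies and stores Hermitian matrices $H_0,\dots,H_L$, initially zero. For the current observable $E$, the corrected readings are
\begin{align*}
Y_0&=-\gamma_0\tr\big(F'(H_0)E\big),\\
Y_j&=\big[E-\tfrac12(H_jE+EH_j)\big]_j-\gamma_j\tr\big(F'(H_j)E\big),\qquad j\in[1:L].
\end{align*}
Here $Y_0$ is a known number. The other readings are operators on distinct batches, so all readings commute. For $j\in[1:L]$ and $s\in\{\pm1\}$, put
\[
D_{j,s}=s(Y_{j-1}-Y_j),\qquad Z_{j,s}=\frac{\ell}{\tau_j}\,(D_{j,s}-2\tau_j).
\]
A \emph{sweep} applies the soft tests of the $2L$ operators $Z_{j,s}$ in a fixed order, stopping at the first alarm.
\begin{itemize}
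\item If there is no alarm, the run answers $Y_0$ and begins a sweep for the next observable.
\item If test $(j,s)$ raises an alarm, the run updates
\begin{equation}\label{eq:update}
H_{j-1}\leftarrow H_{j-1}+s\theta_j\gamma_{j-1}E,\qquad H_j\leftarrow H_j-s\theta_j\gamma_jE .
\end{equation}
It \emph{aborts} if this is its $K$th alarm or if some $\|H_i\|_p$ now exceeds $1$. Otherwise it recomputes the readings and begins a new sweep for the same $E$.
\end{itemize}
After an abort, a new run on fresh copies takes over at the pending observable. The estimator holds enough copies for $R=\lceil\log(2/\beta)\rceil$ runs, and answers arbitrarily if all of them abort.

A run makes at most $m+K$ sweeps, and hence at most $U$ tests. Before every test, $\|H_i\|\le\|H_i\|_p\le1$ for all $i$. An update changes a matrix by at most $\tau_j/4$ in operator norm, so $\|H_i\|\le2$ holds even at an abort.

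\subsection{Back-action and the potential}
We analyze one run, with the randomness of the analyst fixed. Let $\psi$ be a purification of $\rho$, and regard each copy as starting in the state $\psi$. The matrices $E$ and $H_j$ act as the identity on the purifying system, so outcome probabilities are unaffected. Conditionally on the outcomes so far, the register is in a pure state, denoted by $\Psi$.

The first Lemma says that the mean effect of a test on one copy is quadratic in its strength and proportional to the probability of an alarm.

\begin{lemma}\label{lem:backaction}
Let $Z=B+B'$, where $B$ is Hermitian, acts on one copy and has $\|B\|\le\kappa\le1/4$, and $B'$ is Hermitian and acts on the other copies. For every Hermitian $Q$ acting on the same copy as $B$, the soft test of $Z$ satisfies
\[
M_0QM_0+M_1QM_1\preceq Q+2\kappa^2\|Q\|\,f(Z).
\]
\end{lemma}

For a Hermitian matrix $H$, define the one-copy operator
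\[
Q(H)=8\big(I-|\psi\rangle\langle\psi|\big)-H+\tr(\rho H)I+\tfrac12H^2 .
\]
Note that $\|Q(H)\|\le11$ when $\|H\|\le1$. The potential is $\Phi=\sum_{j=0}^L\Phi_j(H_j,\Psi)$, where
\[
\Phi_0(H,\Psi)=F(H)+\frac{\tr(\rho H)}{\gamma_0}+\frac1{64},\qquad
\Phi_j(H,\Psi)=F(H)+\frac{\avg{[Q(H)]_j}_\Psi}{\gamma_j}\quad(j\ge1).
\]
It is used only in the analysis. Its initial value is $1/64$.

\begin{lemma}\label{lem:potential}
For every $j\in[0:L]$ and every unit vector $\Psi$, the following hold.
\begin{enumerate}
\item[(a)] If $\|H\|\le2$, then $\Phi_j(H,\Psi)\ge0$. If moreover $\|H\|_p>1$, then $\Phi_j(H,\Psi)\ge3/4$.
\item[(b)] For every real $\theta$, with $\mu=\tr(\rho E)$,
\[
\Phi_j(H_j+\theta\gamma_jE,\Psi)\le\Phi_j(H_j,\Psi)-\theta\big(\avg{Y_j}_\Psi-\mu\big)+\theta^2v_j .
\]
\end{enumerate}
\end{lemma}

Both Lemmas are proved in Appendix~\ref{app:aux}. We now combine them. Let $\Phi^{(u)}$ be the potential after $u$ tests and their updates, and let $N_u$ be the number of alarms among those tests. Both are held constant once the run has ended.

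\begin{lemma}\label{lem:super}
The process
\[
W_u=\Phi^{(u)}+\frac{N_u}{K}+\frac{U-u}{64U},\qquad u\in[0:U],
\]
is a non-negative supermartingale with $W_0=1/32$. Consequently, for every $x>0$,
\begin{equation}\label{eq:ville}
\Pr\Big\{\max_uW_u\ge x\Big\}\le\frac1{32x}.
\end{equation}
\end{lemma}
\begin{IEEEproof}
Non-negativity follows from Lemma~\ref{lem:potential}(a), and $W_u$ decreases once the run has ended. Condition on a history after which test $(j,s)$ is applied to the state $\Psi$. Write $D=D_{j,s}$ and $Z=Z_{j,s}$. Let $\pi=\avg{f(Z)}_\Psi$ be the probability of an alarm, and put
\[
g=\theta_j\tau_j=\frac{\tau_j^2}{4v_{j-1}} .
\]
We account first for the measurement, with the matrices fixed, and then for the update.

\emph{Measurement.} The term $\Phi_0$ does not depend on the state. If $i\ge1$ and $i\notin\{j-1,j\}$, then $[Q(H_i)]_i$ commutes with the Kraus operators, so the mean of $\Phi_i$ is unchanged. If $i\ge1$ and $i\in\{j-1,j\}$, each copy of batch $i$ contributes to $Z$ a term of norm at most $\kappa=2\ell/(\tau_jn_i)$. Since $\tau_{i+1}\le\tau_j$ and $v_{i-1}\ge v_{j-1}\ge\gamma_i$, we have $n_i\ge54\ell\tau_j^{-2}\sqrt{v_{j-1}/\gamma_i}$, and in particular $\kappa\le1/4$. Applying Lemma~\ref{lem:backaction} to each copy and averaging, the mean of $\Phi_i$ increases by at most
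\begin{equation}\label{eq:damage}
\frac{22\kappa^2\pi}{\gamma_i}=\frac{88\,\ell^2\pi}{\gamma_i\tau_j^2n_i^2}\le\frac{88}{54^2}\cdot\frac{\tau_j^2\pi}{v_{j-1}}\le\frac{g\pi}8 .
\end{equation}
The measurement thus increases the mean of $\Phi$ by at most $g\pi/4$.

\emph{Update.} After an alarm the state is $\Psi'=M_1\Psi/\sqrt\pi$. Apply Lemma~\ref{lem:potential}(b) in this state, to index $j-1$ with $\theta=s\theta_j$ and to index $j$ with $\theta=-s\theta_j$. The terms containing $\mu$ cancel, and \eqref{eq:update} changes $\Phi$ by at most
\[
-\theta_j\avg{D}_{\Psi'}+2\theta_j^2v_{j-1}=-\theta_j\avg{D}_{\Psi'}+\frac g2 .
\]
Since $M_1$ is a function of $D$, we have $\pi\avg{D}_{\Psi'}=\avg{f(Z)D}_\Psi$. At an eigenvalue $\tau_j-x$ of $D$ with $x\ge0$, the value of $f(Z)$ is at most $e^{-\ell}e^{-\ell x/\tau_j}$, and $xe^{-\ell x/\tau_j}\le\tau_j$. Hence
\[
f(Z)D\succeq\tau_jf(Z)-\tau_je^{-\ell}I .
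\]
The update therefore contributes at most $-g\pi/2+ge^{-\ell}$ to the mean of $\Phi$.

In total, the mean of $\Phi$ changes by at most $-g\pi/4+ge^{-\ell}$. The mean of $N_u/K$ increases by $\pi/K\le g\pi/4$. Finally, $g\le1/\gamma_L$ gives $ge^{-\ell}\le1/(64U)$. This proves the supermartingale property, and \eqref{eq:ville} is the maximal inequality for non-negative supermartingales.
\end{IEEEproof}

\subsection{Accuracy and number of copies}
\begin{IEEEproof}[Proof of Theorem~\ref{thm:upper}]
At an abort, $W_u\ge3/4$ by Lemma~\ref{lem:potential}(a) or because $N_u=K$. By \eqref{eq:ville}, a run aborts with probability at most $1/24$. We bound the error of its answers in two steps.

\emph{The answer is close to the mean of the last reading.} Condition on the start of a sweep, in the state $\Psi$. As the readings commute,
\[
|Y_0-Y_L|\preceq3\bar\tau I+\Xi,\qquad\text{where }\ \Xi=\sum_{j,s}(D_{j,s}-3\tau_j)_+ .
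\]
A silent sweep has the Kraus operator $M=\prod_{j,s}\sqrt{I-f(Z_{j,s})}$, a product of commuting contractions. At an eigenvalue $3\tau_j+x$ of $D_{j,s}$ with $x\ge0$, the value of $I-f(Z_{j,s})$ is at most $e^{-\ell}e^{-\ell x/\tau_j}$. It follows that $M\Xi M\preceq2\bar\tau e^{-\ell}I$.

The sweep is silent with probability $\|M\Psi\|^2$, and then leaves the state $\Psi'=M\Psi/\|M\Psi\|$. If $\avg{\Xi}_{\Psi'}>\bar\tau$, this probability is at most $2e^{-\ell}$. A union bound over the sweeps shows that, except with probability $2(m+K)e^{-\ell}\le\gamma_L/64$, every answer of the run satisfies
\begin{equation}\label{eq:chain}
\big|Y_0-\avg{Y_L}_{\Psi'}\big|\le4\bar\tau\le\epsilon/2 .
\end{equation}

\emph{The mean of the last reading is close to the truth.} Apply Lemma~\ref{lem:potential}(b) in the state $\Psi'$, with $j=L$ and $\theta=\pm\epsilon/(8\gamma_L)$. The left side is non-negative by part (a), and $v_L\le2\gamma_L$ by the choice of $L$. Therefore
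\begin{equation}\label{eq:top}
\big|\avg{Y_L}_{\Psi'}-\mu\big|\le\frac{8\gamma_L}{\epsilon}\,\Phi+\frac\epsilon4 .
\end{equation}
By \eqref{eq:ville}, except with probability $\gamma_L/\epsilon^2$, we have $\Phi\le\epsilon^2/(32\gamma_L)$ throughout the run. The right side of \eqref{eq:top} is then at most $\epsilon/2$. Together with \eqref{eq:chain}, this shows that a run gives an answer with error above $\epsilon$ with probability at most $2\gamma_L/\epsilon^2\le\beta/4$.

\emph{Restarts.} Each run uses untouched copies, so these bounds hold conditionally on all earlier runs. Run $i$ is started with probability at most $24^{1-i}$. The total failure probability is thus at most $\frac{24}{23}\cdot\frac\beta4+24^{-R}\le\beta$.

\emph{Number of copies.} We have
\[
\sqrt{v_{j-1}/\gamma_j}=\sqrt{4+128p\gamma_j}\le2+24\sqrt p\,2^{-j},\qquad
\tau_{j+1}^{-2}\le(56/\epsilon)^2\min\{L^2,2^{(j+1)/2}\}.
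\]
Hence $\sum_{j=1}^Ln_j=\Oc\big(\ell\epsilon^{-2}(L^3+\sqrt p)\big)$. Since $L=\Oc(\log\frac p{\epsilon\beta})$, we get $L^3=\Oc(\sqrt p+\log^3\frac1{\epsilon\beta})$ and $\ell=\Oc(\log\frac{mp}{\epsilon\beta})$. Multiplying by $R$ gives \eqref{eq:upper}.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Corollary~\ref{cor:rank}]
Take $p=\log r$. Then $\|E\|_p^p\le\tr E^2\le r$, so $\|E\|_p\le2$. This is the only property of $d$ used above.
\end{IEEEproof}

\section{Proof of the dimension-free bound}\label{app:free}
\begin{IEEEproof}[Proof of Proposition~\ref{prop:free}]
We use one run of the estimator of Appendix~\ref{app:upper}, with $F\equiv0$ and without index $0$. Sweeps consist of the tests $(j,s)$ with $j\in[2:L]$. The parameters are
\begin{gather*}
L=\lceil\log(1/\epsilon)\rceil+1,\quad K=\lceil8L/\epsilon\rceil,\quad\tau_j=\tau=1/K,\quad v_j=\gamma_j=4^{1-j}\tau/16,\\
J=\lceil\log(4K)\rceil,\quad U=(2L+J)(m+K).
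\end{gather*}
The formulas for $\theta_j$, $\ell$ and $n_j$ are unchanged, except that batch $1$ receives $\lceil301\,\ell\sqrt{mJ}\,\tau^{-3/2}\rceil$ additional copies. The run aborts only at its $K$th alarm. Each alarm moves a matrix by at most $\tau/4$, so $\|H_j\|\le1/4$ and $\|Y_j\|\le2$ throughout.

After a silent sweep, the answer is found by bisecting $[-2,2]$ a total of $J$ times. At midpoint $x$ we apply the soft test of $(\ell/\tau)(Y_1-x)$, and keep the upper half on outcome $1$ and the lower half otherwise. These outcomes cause no update and are not counted as alarms. The answer $a$ is the midpoint of the final interval, whose length is at most $\tau$.

\emph{Potential.} With $F\equiv0$, the proof of Lemma~\ref{lem:potential} still gives non-negativity and part (b) for $j\ge1$, now with $v_j=\gamma_j$. The calculation in Lemma~\ref{lem:super} applies to the tests of a sweep, because $g/4\ge\tau^2/(16\gamma_1)=1/K$. By Lemma~\ref{lem:backaction}, as in \eqref{eq:damage}, each of the at most $mJ$ bisection tests increases the mean of $\Phi$ by at most
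\[
\frac{88\,\ell^2}{\gamma_1\tau^2n_1^2}\le\frac1{64mJ}.
\]
In place of $\Phi_0$, include in $W_u$ a term that starts at $1/64$ and drops by $1/(64mJ)$ at each bisection test. Then $W_u$ is again a non-negative supermartingale starting at $1/32$. By \eqref{eq:ville}, the run aborts with probability at most $1/32$. By \eqref{eq:top}, the mean of $Y_L$ is within $\epsilon/2$ of $\mu$ at every answer, except with probability $\gamma_L/\epsilon^2\le1/16$.

\emph{Accuracy.} All Kraus operators of a sweep and of the ensuing bisection are functions of the commuting readings. We may therefore compute as if their joint eigenvalues $(y_1,\dots,y_L)$ were drawn first. If some $|y_{j-1}-y_j|$ exceeds $3\tau$, the sweep is silent with probability at most $e^{-\ell}$. A bisection step with $|y_1-x|>\tau$ chooses the wrong half with probability at most $e^{-\ell}$, and if no step does so then $|a-y_1|\le3\tau$. Since always $|a-y_L|\le4$, the state $\Psi'$ at the answer satisfies
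\[
\Ex\Big[\mathbf 1\{\text{silent}\}\,\big\langle(|a-Y_L|-3L\tau)_+\big\rangle_{\Psi'}\Big]\le4(J+1)e^{-\ell}.
\]
We have $3L\tau\le3\epsilon/8$. By Markov's inequality and a union bound over the sweeps, all answers satisfy $|a-\avg{Y_L}_{\Psi'}|\le\epsilon/2$, except with probability $32Ue^{-\ell}/\epsilon=\gamma_L/(2\epsilon)\le1/64$.

The three failure probabilities sum to less than $1/3$. The number of copies is $\Oc(\ell LK^2+\ell\sqrt{mJ}K^{3/2})$ with $\ell=\Oc(\log(m/\epsilon))$, which is within the stated bound.
\end{IEEEproof}

\section{Proofs of Auxiliary Lemmas}\label{app:aux}
\begin{IEEEproof}[Proof of Lemma~\ref{lem:fp}]
Fix the independent randomness and let $\Gamma(x)=\Ex[e\mid\vartheta=x]$. This is a Lipschitz function with $|\Gamma|\le1$. Differentiating the finite sum that defines it gives, for almost every $x$,
\[
x(1-x)\Gamma'(x)=\Ex\Big[e\sum_i(y_i-x)\,\Big|\,\vartheta=x\Big]-48\lambda\,x(1-x)\Pr\big\{|\hat y-\lambda x|<\tfrac1{48}\,\big|\,\vartheta=x\big\}.
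\]
By integration by parts, the integral of the left side over $[0,1]$ is $\int_0^1(2x-1)\Gamma(x)\,dx\ge-1/2$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:backaction}]
All operators in the statement commute with $B'$, so it suffices to work in an eigenspace of $B'$, with eigenvalue $x$. There the spectrum of $Z$ lies in $[x-\kappa,x+\kappa]$. Since $M_0^2+M_1^2=I$,
\[
M_0QM_0+M_1QM_1-Q=-\frac12\sum_{a\in\{0,1\}}[M_a,[M_a,Q]].
\]
The derivatives of $\sqrt f$ and $\sqrt{1-f}$ are both at most $\frac12\sqrt f$ in absolute value, and $\ln f$ is $1$-Lipschitz. Each $M_a$ is therefore within $\frac\kappa2\sqrt{e^\kappa f(x)}$ of a multiple of the identity in operator norm. Subtracting that multiple does not change a commutator, so
\[
\big\|[M_a,[M_a,Q]]\big\|\le\kappa^2e^\kappa f(x)\|Q\| .
\]
The claim follows from $f(x)I\preceq e^\kappa f(Z)$ and $e^{2\kappa}\le2$.
\end{IEEEproof}

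\begin{IEEEproof}[Proof of Lemma~\ref{lem:potential}]
(a) Since $\gamma_0=4$ and $|\tr(\rho H)|\le\|H\|_p$, we have $\Phi_0\ge(\|H\|_p-\frac18)^2$. This gives both claims for $j=0$.

For $j\ge1$ it suffices to show $Q(H)\succeq0$. Let $\varphi$ be a unit vector of one purified copy, with its phase chosen so that $a=\langle\psi|\varphi\rangle\ge0$. Put $\eta=\varphi-\psi$, so that $\|\eta\|^2=2(1-a)\le2(1-a^2)$. Then
\begin{align*}
\avg{H}_\varphi-\tr(\rho H)&=2\operatorname{Re}\langle\eta|H|\varphi\rangle-\langle\eta|H|\eta\rangle\\
&\le\tfrac12\|H\varphi\|^2+2\|\eta\|^2+\|H\|\,\|\eta\|^2\\
&\le\tfrac12\avg{H^2}_\varphi+8(1-a^2),
\end{align*}
which is the inequality $\avg{Q(H)}_\varphi\ge0$.

(b) Ball, Carlen and Lieb \cite[Theorem~1]{bcl} proved that, for $2\le p<\infty$ and all matrices $A,B$,
\[
\left(\frac{\|A+B\|_p^p+\|A-B\|_p^p}{2}\right)^{2/p}\le\|A\|_p^2+(p-1)\|B\|_p^2 .
\]
With the power mean inequality and $\|E\|_p\le2$, this gives $F(H+xE)+F(H-xE)\le2F(H)+8px^2$ for real $x$. By convexity, $F(H-xE)\ge F(H)-x\tr(F'(H)E)$. Hence
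\begin{equation}\label{eq:smooth}
F(H+xE)\le F(H)+x\tr\big(F'(H)E\big)+8px^2 .
\end{equation}
For $j=0$, take $x=\theta\gamma_0$ in \eqref{eq:smooth} and note that the linear term of $\Phi_0$ increases by $\theta\mu$. For $j\ge1$, take $x=\theta\gamma_j$ and combine \eqref{eq:smooth} with $E^2\preceq I$ and the identity
\[
Q(H+xE)=Q(H)-x\big(E-\tfrac12(HE+EH)-\mu I\big)+\tfrac12x^2E^2 .
\]
In both cases the terms linear in $\theta$ sum to $-\theta(\avg{Y_j}_\Psi-\mu)$, and the quadratic terms are at most $\theta^2(8p\gamma_j^2+\gamma_j/2)\le\theta^2v_j$.
\end{IEEEproof}

\end{document}
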